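\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem*{thm*}{Theorem}
\newtheorem*{cor*}{Corollary}
\newtheorem*{prop*}{Proposition}

\newcommand{\boA}{\mathcal{A}}
\newcommand{\boC}{\mathcal{C}}
\newcommand{\boD}{\mathcal{D}}
\newcommand{\boH}{\mathcal{H}}
\newcommand{\boM}{\mathcal{M}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\renewcommand{\epsilon}{\varepsilon}
\renewcommand{\phi}{\varphi}
\DeclareMathOperator{\tr}{Tr}
\DeclareMathOperator{\im}{Im}
\newcommand{\ba}[1]{\overline{#1}}

\begin{document}
\title{Decomposing $L^2$ of the $SU(2)$ character variety\\ via multicurves and twist flows}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
For a closed oriented surface of genus $g\ge 2$, we decompose the unitary representation of the mapping class group on the square integrable functions on the $SU(2)$ character variety. It has exactly three irreducible summands, one of which consists of the constants. This solves a problem of Goldman for the group $SU(2)$. As a corollary, we find all the self-joinings and factors of the action. We also prove that every non-central normal subgroup of the mapping class group acts ergodically.
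\end{abstract}

\section{Introduction}

When a group preserves a probability measure, it acts unitarily on the square integrable functions. Ergodicity and weak mixing describe the finite dimensional part of this representation. The infinite dimensional part is usually much harder to describe, and for a discrete group it need not contain any irreducible subspace.

The example studied here comes from surfaces. Let $\Sigma$ be a closed oriented surface of genus $g$ with mapping class group $\Gamma_g$, and let
$$X=\hom(\pi_1(\Sigma),SU(2))/SU(2).$$
The symplectic form of $X$ gives a $\Gamma_g$-invariant probability measure $\mu$. Goldman proved that the action is ergodic and weakly mixing \cite{Go97}, and he asked for the decomposition of $L^2(X)$ into irreducible representations \cite[Section 2]{Go06}. The same representation appears in quantum topology: March\'e and Narimannejad \cite{MN} obtained it as a limit of the representations $V_p\otimes V_p^*$ given by TQFT.

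We work with their description of it. A {\it multicurve} is an isotopy class of disjoint unions of essential simple closed curves, and it defines a function on $X$, the product of the traces along its components. These functions are linearly independent, they span a dense subspace of $L^2(X)$, and $\Gamma_g$ permutes them. Each one depends only on the moment map of the torus action attached to some pants decomposition, and this moment map is uniformly distributed in a polytope.

Some invariant subspaces are visible at once. The group $H^1(\Sigma,\Z_2)$ acts on $X$ by {\it sign changes}, that is, by multiplying a representation by a character with values in $\pm1$. Its eigenspaces give an orthogonal sum
$$L^2(X)=\bigoplus_{h\in H_1(\Sigma,\Z_2)}\boH_h,$$
where $\boH_h$ is the closed span of the multicurves of class $h$. Let $\boH_+$ be the orthogonal complement of the constants in $\boH_0$, and let $\boH_-$ be the sum of the $\boH_h$ for $h\neq 0$.

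There are infinitely many orbits of multicurves, so one might expect many more invariant subspaces. This is what happens for $g=1$, where Fourier series identify $L^2(X)$ with $\ell^2(\Z^2/\pm1)$. Our main result says that in higher genus there are none.

\begin{thm*}
Let $g\ge 2$. The three summands of
$$L^2(X)=\C\oplus\boH_+\oplus\boH_-$$
are irreducible and pairwise inequivalent representations of $\Gamma_g$.

More precisely, let $n>0$ be even and let $\Gamma_g(n)$ be the subgroup generated by the $n$-th powers of all Dehn twists. Then $\C$, $\boH_+$ and the spaces $\boH_h$ for $h\ne 0$ are irreducible and pairwise inequivalent representations of $\Gamma_g(n)$.
\end{thm*}

Recall that a {\it self-joining} is a probability measure on $X\times X$, invariant under the diagonal action, whose two marginals are $\mu$. The theorem determines all of them.

\begin{cor*}
Let $g\ge2$. Every self-joining of the action of $\Gamma_g$ on $X$ is a convex combination of $\mu\otimes\mu$, the diagonal measure, and the average of the measures carried by the graphs of the non-trivial sign changes.

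Up to null sets, the identity is the only measure preserving map of $X$ commuting with $\Gamma_g$, and the only factors of the action are $X$, $X/H^1(\Sigma,\Z_2)$ and a point.
\end{cor*}

\begin{proof}
A self-joining $J$ defines a contraction $B$ commuting with $\Gamma_g$ by $\langle Bf,f'\rangle=\int f(x)\ba{f'(y)}\,dJ(x,y)$, and $B$ determines $J$. The three joinings in the statement are mutually singular, because a non-trivial sign change moves almost every point. Their operators are therefore linearly independent. By the theorem the commutant of $\Gamma_g$ has dimension $3$, so $J$ is a linear combination of these three joinings. Mutual singularity forces the coefficients to be non-negative. Among such combinations, only the diagonal measure is carried by the graph of a map.

The $L^2$ space of a factor is invariant and contains $\C$. It cannot be $\C\oplus\boH_-$, which contains the trace of a non-separating curve but not its square. The three other possibilities are the factors listed.
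\end{proof}

One lemma in the proof also settles the ergodicity of normal subgroups. Funar and March\'e \cite{FuM} proved that the Johnson kernel acts ergodically. For a general normal subgroup, March\'e and Wolff \cite{MW} obtained the weaker conclusion that almost every orbit is dense.

\begin{prop*}
Let $g\ge 2$. Every non-central normal subgroup of $\Gamma_g$ acts ergodically on $X$. In particular, so does every term of the Johnson filtration.
\end{prop*}

\subsection{Plan of the proof}

We show that an operator commuting with $\Gamma_g(n)$ must essentially commute with the multiplication operators by squares of traces. The difficulty is to obtain multiplication operators from mapping classes.

Take two curves meeting once, together with the boundary of the one-holed torus that they fill. Each of the three Dehn twists rotates the orbits of a circle action, through angles $\alpha$, $\beta$ and $\kappa$ which depend on the orbit. The map $(\alpha,\beta,\kappa):X\to\R^3$ has a fold over the surface
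$$\sin\alpha\,\sin\beta=\sin(\kappa/2).$$
The twists do not see the angles themselves, but only their integer multiples modulo $2\pi$. However, the rescaled copies of this surface meet each other in negligible sets, so one copy can be singled out.

In the first step, we form linear combinations of products of the three twists which concentrate on one copy. We prove that they stay bounded on a dense set of vectors, and we compute their weak limit $A$. The operator $A^*A$ is a multiplication operator on a single weight space of the circle actions. This is done in Section \ref{torus}.

In the second step, we vary the one-holed torus to reach every function of mean zero. We then use the basis of multicurves to show that the squares of traces generate all functions invariant under sign changes. Ergodicity finishes the proof. This is done in Section \ref{closed}.

\subsection{Remarks and questions}

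The starting point of this work was \cite{MN}. The theorem has a quantum counterpart: by Larsen and Wang \cite{LW}, the $SO(3)$ quantum representations at prime levels $p\ge5$ have dense projective image for $g\ge2$, so they act irreducibly on traceless endomorphisms. Irreducibility does not pass to Fell limits, and we make no use of this fact. To our knowledge, no irreducible subspace of $L^2(X)$ other than $\C$ was known for $g\ge 2$. A recent survey of the dynamics on character varieties is \cite{CMS}.

Several tools are borrowed. Viewing a Dehn twist as a rotation along a Hamiltonian flow is due to Goldman \cite{Go97}, see also \cite{GX}. Fourier expansions of trace functions along these flows were studied by Charles and March\'e \cite{CM}. Our test operators are operator integrals in the sense of Birman and Solomyak \cite{BS}. Proving irreducibility through renormalized weak limits is a method known for boundary representations, see Bader and Muchnik \cite{BM}. Lemma \ref{mautner} is a variant of the Mautner phenomenon.

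The following questions remain open.
\begin{itemize}
\item[-] Does every non-central normal subgroup act irreducibly on $\boH_+$?
\item[-] What happens for compact groups of higher rank? There a twist sees only one linear combination of several angles, and our argument does not apply.
\item[-] For punctured surfaces, Costantino and Martelli \cite{CoM} join the permutation representation on multicurves to the $L^2$ representation by an analytic family. For closed surfaces of genus $g\ge2$, the theorem shows that these two representations are inequivalent. How does the decomposition change along such a family?
\end{itemize}

\section{Review of the character variety}

This section fixes notation and states the known results that we use. From now on $g\ge2$, and a {\it curve} is an essential simple closed curve up to isotopy. A mapping class and the unitary operator it induces are denoted by the same letter. The same convention applies to a bounded function and its multiplication operator.

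\subsection{Multicurves and the symplectic measure}

For a curve $\gamma$, write $t_\gamma(\rho)=\tr\rho(\gamma)=2\cos\theta_\gamma(\rho)$ with $\theta_\gamma\in[0,\pi]$. For a multicurve, take the product over the components.

\begin{thm}[\cite{Bu,PS}, see also \cite{MN,CM}]\label{basis}
The functions attached to multicurves form a basis of the algebra of functions on $X$ generated by the traces of the elements of $\pi_1(\Sigma)$.
\end{thm}

This algebra is dense in $L^2(X)$ by the Stone--Weierstrass theorem. The irreducible representations form a connected real analytic manifold \cite{NS} which carries $\mu$. Hence a non-zero element of the algebra is non-zero almost everywhere.

\begin{thm}[\cite{JW}, see also {\cite[Section 4]{MN}}]\label{polytope}
Let $(\theta_e)$ be the angles of the $3g-3$ curves of a pants decomposition. The image of $\mu$ under $(\theta_e)$ is the normalized Lebesgue measure of the polytope in $[0,\pi]^{3g-3}$ on which the three angles of each pair of pants satisfy the triangle inequalities and have sum at most $2\pi$.
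\end{thm}

In particular, the angles of two distinct disjoint curves have a joint law with bounded density.

\begin{thm}[\cite{Go97}]\label{ergodic}
The action of $\Gamma_g$ on $(X,\mu)$ is ergodic.
\end{thm}

\subsection{Dehn twists}\label{twists}

Let $T_\gamma$ be the Dehn twist along $\gamma$. A {\it chain} is a sequence of curves in which consecutive curves meet once and the others are disjoint. The following facts are in \cite[Chapters 3 and 4]{FaM}.
\begin{itemize}
\item[-] If $\gamma$ and $\gamma'$ cannot be made disjoint, then $T_\gamma(\gamma')\neq\gamma'$.
\item[-] If $\gamma$ and $\delta$ meet once and $c$ bounds a regular neighborhood of their union, then $(T_\gamma T_\delta)^6=T_c$. If $\zeta_1,\dots,\zeta_k$ is a chain with $k$ odd, then $(T_{\zeta_1}\cdots T_{\zeta_k})^{k+1}$ is the product of the twists along the two boundary components of its regular neighborhood.
\item[-] Twists along non-separating curves are all conjugate. The group $\Gamma_g$ is generated by the twists along the {\it Humphries curves} $c_0,\dots,c_{2g}$. Here $c_1,\dots,c_{2g}$ is a chain, which gives a basis of $H_1(\Sigma,\Z_2)$, and $c_0$ is a boundary component of a regular neighborhood of $c_1\cup c_2\cup c_3$. The curve $c_0$ meets $c_4$ once and misses the other curves. Any two curves meeting once can be taken as $c_1,c_2$.
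\end{itemize}

\subsection{Twist flows}\label{flows}

Let $\gamma$ and $\delta$ meet once, and let $c$ bound a regular neighborhood of their union. Choose generators of the fundamental group of this one-holed torus, representing $\gamma$ and $\delta$, whose commutator represents $c$. Let $a,b$ be their images under a representation, viewed as unit quaternions. Write
$$a=\pm e^{\alpha u},\qquad b=\pm e^{\beta v},\qquad aba^{-1}b^{-1}=e^{\kappa w},$$
with $\alpha,\beta\in[0,\pi/2]$, $\kappa\in[0,\pi]$, and $u,v,w$ unit imaginary quaternions. Thus $\alpha=\min(\theta_\gamma,\pi-\theta_\gamma)$, $\beta=\min(\theta_\delta,\pi-\theta_\delta)$ and $\kappa=\theta_c$. Each of $u,v,w$ is determined when the corresponding angle is in the interior of its range, which holds almost everywhere. There we define three actions of $\R/2\pi\Z$:
$$R_t(a,b)=(a,be^{tu}),\quad R'_t(a,b)=(ae^{tv},b),\quad R''_t(a,b)=(e^{tw}ae^{-tw},e^{tw}be^{-tw}).$$
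The representation is left unchanged on the other side of $c$. These are Goldman's Hamiltonian twist flows \cite{Go86}, up to reversing time on an invariant subset, so they preserve $\mu$.

The action $R$ preserves $\alpha$ and $\kappa$, and $R'$ preserves $\beta$ and $\kappa$. The action $R''$ preserves the three angles and commutes with $R$ and $R'$. The maps $\sigma=R_\pi$ and $\sigma'=R'_\pi$ are the sign changes dual to $\gamma$ and $\delta$, and they commute with the three actions.

Let $L_k$ be the space of $f\in L^2(X)$ with $f\circ R_t=e^{ikt}f$, and let $\Pi_k$ be the orthogonal projection onto it. Define $L'_k,\Pi'_k$ and $L''_k,\Pi''_k$ in the same way.

Up to inversion, $T_\gamma$ sends $(a,b)$ to $(a,ba)$, $T_\delta$ sends it to $(ab,b)$, and $T_c$ is $R''_\kappa$. So for even $n>0$, suitable choices $U=T_\gamma^{\pm n}$, $V=T_\delta^{\pm n}$ and $W=T_c^{\pm n}$ satisfy
\begin{equation}\label{spectral}
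U=e^{ink\alpha}\text{ on }L_k,\qquad V=e^{ink\beta}\text{ on }L'_k,\qquad W=e^{ink\kappa}\text{ on }L''_k.
\end{equation}
The law of $\alpha$ has no atom, and $T_\gamma$ preserves each orbit of $R$. Hence $L_0$ is the space of fixed vectors both of $T_\gamma^n$ and of $T_\gamma$. The same holds for $\delta$ and $c$.

\section{Limits of twists on a one-holed torus}\label{torus}

\subsection{Settings}

Fix an even $n>0$, and let $\boA$ be the von Neumann algebra generated by $\Gamma_g(n)$ on $L^2(X)$. A bounded operator belongs to $\boA$ if and only if it commutes with the commutant $\boA'$. We keep the curves $\gamma,\delta,c$ and the notation of Section \ref{flows}. The projections $\Pi_0,\Pi'_0,\Pi''_0$ lie in $\boA$, being spectral projections of $U,V,W$. The goal of this section is the following statement.

\begin{thm}\label{local}
The algebra $\boA$ contains $\sigma(1-\Pi''_0)$, and it contains $m(\alpha)(1-\Pi_0'')$ for every bounded Borel function $m$.
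\end{thm}

\subsection{The fold}

Let $\xi=\langle \im a,\im b\rangle$, a function on $X$. The trace of $aba^{-1}b^{-1}$ is $2-4|\im a\times\im b|^2$. This gives
$$\xi^2=\Delta(\alpha,\beta,\kappa),\qquad\text{where}\quad\Delta=\sin^2\alpha\,\sin^2\beta-\sin^2(\kappa/2).$$
We set
$$F=\{\xi=0,\ 0<\alpha,\beta<\pi/2\}\subset X,\qquad \boC=\{\Delta=0\}\subset(0,\pi/2)^2\times(0,\pi).$$
Any two of the three angles are coordinates on $\boC$. For instance, $\boC$ is the graph of
$$\alpha_0(\beta,\kappa)=\arcsin\frac{\sin(\kappa/2)}{\sin\beta},\qquad 0<\kappa<2\beta<\pi.$$

The subset $\{0<\kappa<2\beta<\pi\}$ of $X$ has full measure. On it, the orthogonal projection of $a$ to the plane spanned by $1$ and $v$ has length $\cos\alpha_0(\beta,\kappa)>0$, and $R'_t$ rotates this projection through the angle $t$. So each orbit of $R'$ in this subset meets $F$ in exactly two points, exchanged by $\sigma'$. For $y\in F$ we have
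\begin{equation}\label{orbit}
\cos\alpha(R'_ty)=\cos\alpha(y)\,|\cos t|,\qquad |\xi(R'_ty)|=\cos\alpha(y)\sin\beta(y)\,|\sin t|.
\end{equation}
As $\mu$ is invariant, there is a unique $\sigma'$-invariant probability measure $\nu'$ on $F$ with
$$\int_X f\,d\mu=\int_F\Big(\frac1{2\pi}\int_0^{2\pi}f(R'_ty)\,dt\Big)d\nu'(y).$$
The pair $(\beta,\kappa)$ has the same law under $\nu'$ and $\mu$, and this law has bounded density by Theorem \ref{polytope}. Restriction to $F$ identifies $L'_k$ isometrically with the functions in $L^2(F,\nu')$ on which $\sigma'$ acts by $(-1)^k$.

Exchanging $a$ and $b$, we get the same statements for $R$, with the same set $F$ and a measure $\nu$. We now compare $\nu$ and $\nu'$. Fix a smooth function $\vartheta\ge0$ with compact support in $(-1,1)$ such that $\int_\R\vartheta(s^2)ds=1$.

\begin{lem}\label{delta}
The measures $\nu'/(\pi\cos\alpha\sin\beta)$ and $\nu/(\pi\sin\alpha\cos\beta)$ on $F$ are equal. Call this measure $\lambda$. If $f$ is continuous with compact support in $\{0<\alpha,\beta<\pi/2,\ 0<\kappa<\pi\}$, then
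$$\lim_{\epsilon\to0}\int_X\epsilon^{-1}\vartheta(\xi^2/\epsilon^2)f\,d\mu=\int_Ff\,d\lambda.$$
\end{lem}

\begin{proof}
On the orbits of $R'$ meeting the support of $f$, the number $\cos\alpha(y)\sin\beta(y)$ is bounded away from zero. By \eqref{orbit}, the average of the integrand over the orbit of $y$ is uniformly bounded and converges to
$$\frac{f(y)+f(\sigma'y)}{2\pi\cos\alpha(y)\sin\beta(y)}.$$
Dominated convergence gives the limit with the first measure. The same computation along $R$ gives it with the second one, so the two measures agree.
\end{proof}

The next lemma allows us to distinguish the weights of the circle actions.

\begin{lem}\label{rigid}
Let $\Lambda=(\Lambda_1,\Lambda_2,\Lambda_3)$ be a product of three invertible affine maps of $\R$. If $\Lambda$ sends a non-empty open subset of $\boC$ into $\boC$, then $\Lambda$ is the identity.
\end{lem}

\begin{proof}
The tangent plane of $\boC$ is the kernel of $\cot\alpha\,d\alpha+\cot\beta\,d\beta-\frac12\cot(\kappa/2)\,d\kappa$. On the given open set, this form is proportional to its pull-back by $\Lambda$. If $s_1,s_2,s_3$ are the slopes of the three maps, we obtain
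$$\frac{s_1\cot(\Lambda_1\alpha)}{\cot\alpha}=\frac{s_2\cot(\Lambda_2\beta)}{\cot\beta}=\frac{s_3\cot((\Lambda_3\kappa)/2)}{\cot(\kappa/2)}.$$
Since $\alpha$ and $\beta$ are coordinates on $\boC$, the common value is a non-zero constant. The meromorphic functions $\cot(\Lambda_1\alpha)$ and $\cot\alpha$ then have the same poles, so $\Lambda_1\alpha=\pm\alpha+p\pi$ with $p\in\Z$. Both $\alpha$ and $\Lambda_1\alpha$ lie in $(0,\pi/2)$ on our open set, hence $\Lambda_1$ is the identity. The same argument applies to $\beta$ and to $\kappa/2$.
\end{proof}

\subsection{The test operators}

For a triple of integers $\mathbf j=(j,j',j'')$, define
$$e_{\mathbf j}(\alpha,\beta,\kappa)=(nj\alpha,\,nj'\beta,\,nj''\kappa)\in(\R/2\pi\Z)^3.$$
Fix a triple $\mathbf k=(k,k',k'')$ of non-zero integers. Call a point of $\boC$ {\it admissible} if no coordinate of $e_{\mathbf k}$ vanishes there. The other points form a closed null subset of $\boC$.

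Choose a small open box $\Omega=I_1\times I_2\times I_3$ around an admissible point. We require that on its closure $e_{\mathbf k}$ is injective, no coordinate of $e_{\mathbf k}$ vanishes, and $0<\kappa<2\alpha<\pi$, $0<\kappa<2\beta<\pi$. Let $\chi(\alpha,\beta)$ be a real smooth function with compact support in $I_1\times I_2$, such that the part of $\boC$ above its support lies in $\Omega$. For small $\epsilon$, the function
$$G_\epsilon=\epsilon^{-1}\chi(\alpha,\beta)\,\vartheta(\Delta/\epsilon^2)$$
on $[0,\pi/2]^2\times[0,\pi]$ has compact support in $\Omega$. We extend it by zero to $\R^3$.

Let $\psi_\epsilon$ be the smooth function on $(\R/2\pi\Z)^3$ which is supported in $e_{\mathbf k}(\Omega)$ and satisfies $\psi_\epsilon\circ e_{\mathbf k}=G_\epsilon$ on $\Omega$. Its Fourier coefficients are summable, so we can define
$$A_\epsilon=\sum_{p,q,r\in\Z}\hat\psi_\epsilon(p,q,r)\,V^qU^pW^r\ \in\boA.$$
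Since $W$ commutes with $U$ and $V$, formula \eqref{spectral} gives
\begin{equation}\label{blocks}
\begin{aligned}
\Pi'_{j'}A_\epsilon f&=\Pi'_{j'}\big((\psi_\epsilon\circ e_{\mathbf j})f\big)&&\text{for }f\in L_j\cap L''_{j''},\\
\Pi_{j}A^*_\epsilon f'&=\Pi_{j}\big((\psi_\epsilon\circ e_{\mathbf j})f'\big)&&\text{for }f'\in L'_{j'}\cap L''_{j''}.
\end{aligned}
\end{equation}
The function $\psi_\epsilon\circ e_{\mathbf j}$ is zero if an entry of $\mathbf j$ is zero. Otherwise
\begin{equation}\label{copies}
\psi_\epsilon\circ e_{\mathbf j}=\sum_\Lambda G_\epsilon\circ\Lambda,
\end{equation}
where $\Lambda$ runs over the affine maps with $e_{\mathbf k}\circ\Lambda=e_{\mathbf j}$. Explicitly, $\Lambda_1\alpha=(j\alpha+2\pi p/n)/k$ with $p\in\Z$, and similarly for $\Lambda_2$ and $\Lambda_3$.

The set $\{0<\alpha<\pi/2,\ 0<\kappa<\pi\}\subset X$ is a smooth manifold of full measure, on which $R$ and $R''$ define a smooth torus action. Let $\boD$ be the span of its smooth compactly supported functions which lie in some $L_j\cap L''_{j''}$. Define $\boD'$ in the same way with $\beta$ and $R'$. Both spaces are dense in $L^2(X)$.

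\begin{lem}\label{bound}
For $f\in\boD$ and $f'\in\boD'$, the norms $\|A_\epsilon f\|$ and $\|A_\epsilon^*f'\|$ stay bounded as $\epsilon\to0$.
\end{lem}

\begin{proof}
By the symmetry of \eqref{blocks} it is enough to treat $f$. We may assume that $f\in L_j\cap L''_{j''}$ with $j,j''\ne0$. Constants $C$ below depend on $f$ and on the fixed data, but not on $\epsilon$, $j'$ or $y$. By \eqref{blocks} and \eqref{copies},
$$\|A_\epsilon f\|^2=\sum_{j'\neq0}\int_F\Big|\sum_\Lambda z_\Lambda\Big|^2d\nu',\qquad z_\Lambda(y)=\frac1{2\pi}\int_0^{2\pi}\big((G_\epsilon\circ\Lambda)f\big)(R'_ty)\,e^{-ij't}dt.$$
Only a bounded number of maps $\Lambda_1$ and $\Lambda_3$ contribute. For a given $j'$, at most $C|j'|$ maps $\Lambda_2$ contribute, and the intervals $\Lambda_2^{-1}(I_2)$ are disjoint, of length at most $C/|j'|$. Hence
$$\Big|\sum_\Lambda z_\Lambda\Big|^2\le C\sum_\Lambda|z_\Lambda|^2.$$

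Along the orbit of $y\in F$, the angles $\beta$ and $\kappa$ are constant, and the minimum of $\alpha$ is $\alpha_0=\alpha_0(\beta,\kappa)$. As $f$ has compact support and $\alpha_0\geq\kappa/2$, there is $\eta>0$ such that only orbits with $\kappa\in[\eta,\pi-\eta]$ and $\alpha_0\in[\eta,\pi/2-\eta]$ contribute. We restrict to these orbits.

Suppose that $(\Lambda_2\beta,\Lambda_3\kappa)\in I_2\times I_3$, as otherwise $z_\Lambda(y)=0$. Set
$$\alpha_\Lambda=\Lambda_1^{-1}\big(\alpha_0(\Lambda_2\beta,\Lambda_3\kappa)\big),\qquad d_\Lambda=|\alpha_\Lambda-\alpha_0(\beta,\kappa)|.$$
On $\Omega$ we have $\Delta=\sin^2\beta\,(\sin^2\alpha-\sin^2\alpha_0)$, so $|\Delta|\ge|\alpha-\alpha_0|/C$. Therefore, as a function of $\alpha$, the term $G_\epsilon\circ\Lambda$ is supported in $|\alpha-\alpha_\Lambda|\le C\epsilon^2$. Its supremum and its total variation are at most $C/\epsilon$.

By \eqref{orbit}, the function $t\mapsto\alpha(R'_ty)$ is monotone on each quarter of the circle, and its derivative on $[0,\pi/2]$ is comparable to $t$. The image of $dt$ thus has density at most $C(\alpha-\alpha_0)^{-1/2}$ on $(\alpha_0,\pi/2)$. The time spent in the support of $G_\epsilon\circ\Lambda$ is then at most $C\min(\epsilon,\epsilon^2d_\Lambda^{-1/2})$, which gives
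\begin{equation}\label{size}
|z_\Lambda|\le C\min\big(1,\ \epsilon\,d_\Lambda^{-1/2}\big).
\end{equation}
The function $f$ is bounded and uniformly Lipschitz along the orbits of $R'$. So $(G_\epsilon\circ\Lambda)f$ has total variation at most $C/\epsilon$ on each orbit, and an integration by parts gives
\begin{equation}\label{parts}
|z_\Lambda|\le \frac{C}{\epsilon|j'|}.
\end{equation}

We claim that there is $j_0$ such that, for each $j'$ with $|j'|>j_0$,
\begin{equation}\label{average}
\sum_\Lambda\int d_\Lambda^{-3/4}\,d\nu'\le C,
\end{equation}
each integral being taken over the orbits retained above for $\Lambda$. Since $(\beta,\kappa)$ has bounded density, we may fix $\kappa$ and integrate with respect to $d\beta$. The domain is then a subinterval of $\Lambda_2^{-1}(I_2)$, because $\alpha_0$ is monotone in $\beta$. On it, $\partial_\beta\alpha_0=-\tan\alpha_0\cot\beta$ is bounded. The same formula shows that $\partial_\beta\alpha_0$ is bounded away from zero on $I_2\times I_3$, so $|\partial_\beta\alpha_\Lambda|\ge|j'|/C$. For large $|j'|$, the difference $\alpha_\Lambda-\alpha_0$ is therefore monotone with slope at least $|j'|/C$ in absolute value, on an interval of length at most $C/|j'|$. The integral of $d_\Lambda^{-3/4}$ over this interval is at most $C/|j'|$. Summing over $\Lambda$ proves the claim.

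We now split the sum over $j'$ into three ranges. The terms with $|j'|\le j_0$ are bounded by \eqref{size}. By \eqref{parts}, those with $|j'|>\epsilon^{-2}$ contribute at most $C\epsilon^{-2}\sum_{|j'|>\epsilon^{-2}}|j'|^{-2}\le C$. In the remaining range, we multiply \eqref{size} to the power $3/2$ by \eqref{parts} to the power $1/2$ and get
$$|z_\Lambda|^2\le C\,\epsilon\,|j'|^{-1/2}d_\Lambda^{-3/4}.$$
By \eqref{average}, this range contributes at most $C\epsilon\sum_{0<|j'|\le\epsilon^{-2}}|j'|^{-1/2}\le C$.
\end{proof}

\subsection{Limit of the test operators}

Elements of $L_k$ and $L'_{k'}$ have restrictions to $F$. On the support of $\chi$, the measures $\lambda$, $\nu$ and $\nu'$ are comparable. Hence there is a bounded operator $A$ such that
$$\langle Af,f'\rangle=\int_F\chi(\alpha,\beta)\,(\Pi_k\Pi''_{k''}f)\,\ba{\Pi'_{k'}f'}\,d\lambda.$$

\begin{lem}\label{limit}
The operator $A$ belongs to $\boA$.
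\end{lem}

\begin{proof}
Take $f\in\boD\cap L_j\cap L''_{j''}$ and $f'\in\boD'\cap L'_{j'}$. We first show that $\langle A_\epsilon f,f'\rangle$ converges to $\langle Af,f'\rangle$. Both vanish if an entry of $\mathbf j$ is zero. Otherwise, with the notation of the previous proof, we have a finite sum
$$\langle A_\epsilon f,f'\rangle=\sum_\Lambda\int_X(G_\epsilon\circ\Lambda)f\ba{f'}\,d\mu=\sum_\Lambda\int_Fz_\Lambda\ba{f'}\,d\nu'.$$

Suppose that $\Lambda$ is not the identity. By Lemma \ref{rigid}, the analytic function $\alpha_\Lambda-\alpha_0$ of $(\beta,\kappa)$ does not vanish identically on any open set. So $d_\Lambda\neq0$ almost everywhere for $\nu'$. By \eqref{size} and dominated convergence, the term of $\Lambda$ tends to zero.

The identity occurs among the maps $\Lambda$ exactly when $\mathbf j=\mathbf k$. Since $\Delta=\xi^2$ on $X$, its term tends to $\int_F\chi f\ba{f'}d\lambda$ by Lemma \ref{delta}. This proves the convergence.

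With Lemma \ref{bound}, it follows that $A_\epsilon f\to Af$ and $A_\epsilon^*f'\to A^*f'$ weakly in $L^2(X)$, for all $f\in\boD$ and $f'\in\boD'$. Let $B\in\boA'$. Passing to the limit in $\langle A_\epsilon f,B^*f'\rangle=\langle Bf,A_\epsilon^*f'\rangle$ gives $\langle BAf,f'\rangle=\langle ABf,f'\rangle$. By density, $A$ commutes with $B$.
\end{proof}

\begin{lem}\label{weights}
Let $k,k''\ne0$. For every bounded Borel function $m$, the algebra $\boA$ contains $m(\alpha,\kappa)\Pi_k\Pi''_{k''}$ and $m(\beta,\kappa)\Pi'_k\Pi''_{k''}$.
\end{lem}

\begin{proof}
Consider the projection $S=\frac12(1+(-1)^{k'}\sigma')\Pi_k\Pi''_{k''}$. By Lemma \ref{delta}, $Af$ is the element of $L'_{k'}$ whose restriction to $F$ is $\chi\,Sf/(\pi\cos\alpha\sin\beta)$. Using that lemma again, we find
$$\|Af\|^2=\int_F\frac{\chi^2\,|Sf|^2}{\pi^2\sin\alpha\cos\alpha\sin\beta\cos\beta}\,d\nu=\int_Xm_\chi(\alpha,\kappa)\,|Sf|^2d\mu.$$
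Here $m_\chi$ is the coefficient of $|Sf|^2$, written in the coordinates $(\alpha,\kappa)$ of $\boC$. The second equality holds because $\alpha$, $\kappa$ and $|Sf|$ are invariant under $R$. So $A^*A=m_\chi(\alpha,\kappa)S$.

Adding the operators obtained for $k'=1$ and $k'=2$, we get $m_\chi(\alpha,\kappa)\Pi_k\Pi''_{k''}\in\boA$. This holds whenever $\chi$ has small support near a point admissible for both values of $k'$. By polarization and partitions of unity, the functions $m_\chi$ span all smooth functions with compact support in this open set of full measure. Weak limits then give every bounded Borel function. The second statement follows by exchanging $\gamma$ and $\delta$.
\end{proof}

\subsection{Proof of Theorem \ref{local}}

It remains to reach the weight $k=0$. The following lemma does this, and it will be used again in Section \ref{closed}.

\begin{lem}\label{fill}
Let $Q,E,E'$ be projections in $\boA$ with $E,E'\le Q$, $E\le\Pi_0$ and $E'\le\Pi'_0$. Assume that $Q$ and $E$ commute with $\alpha$, and that $Q$ and $E'$ commute with $\beta$. Assume also that $\boA$ contains $m(\alpha)(Q-E)$ and $m(\beta)(Q-E')$ for all bounded Borel functions $m$.

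Let $E_0$ be the projection onto the intersection of the ranges of $E$ and $E'$. Then $\boA$ contains $(Q-E_0)m(\alpha)(Q-E_0)$ for all such $m$.
\end{lem}

\begin{proof}
On almost every orbit of $R$, the law of $\beta$ is absolutely continuous, by the analogue of \eqref{orbit}. The Riemann--Lebesgue lemma and dominated convergence show that $\Pi_0e^{is\beta}$ tends strongly to $0$ as $s\to\infty$. So does $Ee^{is\beta}$. Put $Y_s=e^{is\beta}(Q-E')\in\boA$. Then
$$Y_s^*\,m(\alpha)(Q-E)\,Y_s\longrightarrow(Q-E')m(\alpha)(Q-E')$$
strongly, and the limit lies in $\boA$.

Let $B\in\boA'$ and $D=[B,m(\alpha)Q]$. We have just shown that $(Q-E')D(Q-E')=0$. Since $m(\alpha)(Q-E)\in\boA$, we also have $D=EDE$. Thus the compression of $D$ to the closure of the range of $E(Q-E')$ is zero. This closure is the range of $E-E_0$, because the kernel of $Q-E'$ in the range of $E$ is the range of $E_0$. We conclude that
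$$(Q-E_0)D(Q-E_0)=(E-E_0)D(E-E_0)=0.$$
Hence $B$ commutes with $(Q-E_0)m(\alpha)(Q-E_0)$.
\end{proof}

Set $Q=1-\Pi''_0$. Summing the operators of Lemma \ref{weights} over $k,k''\ne0$, we see that $\boA$ contains $m(\alpha)(1-\Pi_0)Q$ and $m(\beta)(1-\Pi'_0)Q$. It also contains every $\Pi_kQ$, and hence $\sigma Q=\sum_k(-1)^k\Pi_kQ$.

Apply Lemma \ref{fill} with $E=\Pi_0Q$ and $E'=\Pi'_0Q$. A vector in both ranges is fixed by $T_\gamma$ and $T_\delta$, hence by $T_c=(T_\gamma T_\delta)^6$. It then lies in $L''_0$, which is the kernel of $Q$, so it is zero. Thus $E_0=0$ and $m(\alpha)Q\in\boA$. This proves Theorem \ref{local}.

\section{Passing to the closed surface}\label{closed}

\subsection{Twists along two distinct curves}

\begin{lem}\label{mautner}
Let $\zeta$ be a non-separating curve and let $\phi\in\Gamma_g$ satisfy $\phi(\zeta)\ne\zeta$. Let $Z$ be a subspace of $L^2(X)$ which is invariant under $T_\zeta$ and fixed pointwise by $\phi$. Then $T_\zeta$ fixes $Z$ pointwise.
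\end{lem}

\begin{proof}
Put $\zeta'=\phi(\zeta)$. We first check that the joint law of $\theta_\zeta$ and $\theta_{\zeta'}$ is absolutely continuous. If the curves are disjoint, this follows from Theorem \ref{polytope}. Otherwise $T_\zeta(\zeta')\ne\zeta'$, so by Theorem \ref{basis} the function $t_{\zeta'}$ is not invariant under the twist flow of $\zeta$. The Poisson bracket $\{t_\zeta,t_{\zeta'}\}$ is then a non-zero analytic function on the manifold of irreducible representations. Hence $(t_\zeta,t_{\zeta'})$ is a submersion almost everywhere, which proves the claim.

Let $P_\zeta$ and $P_{\zeta'}$ be the projections onto the fixed vectors of the two twists. For all $f,f'\in L^2(X)$ we have
$$\lim_{p\to\infty}\langle T_\zeta^{2p}f,T_{\zeta'}^{2p}f'\rangle=\langle P_\zeta f,P_{\zeta'}f'\rangle.$$
Indeed, by density we may assume that $f$ and $f'$ have weights $k$ and $k'$ for the circle actions of $\zeta$ and $\zeta'$. By \eqref{spectral}, the scalar product is the Fourier transform of an integrable function on $\R^2$ at the point $2p(\pm k,\pm k')$. It tends to zero unless $k=k'=0$.

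Now let $f\in Z$. We have $T_{\zeta'}^{2p}f=\phi T_\zeta^{2p}\phi^{-1}f=T_\zeta^{2p}f$. Therefore
$$\|f\|^2=\langle P_\zeta f,P_{\zeta'}f\rangle\le\|P_\zeta f\|\,\|f\|,$$
and $P_\zeta f=f$.
\end{proof}

\begin{proof}[Proof of the proposition of the introduction]
Let $N$ be a normal subgroup containing a non-central element $\phi$. The twists along non-separating curves generate $\Gamma_g$, so $\phi$ moves some non-separating curve $\zeta$. The space $Z$ of vectors fixed by $N$ is invariant under $\Gamma_g$. By Lemma \ref{mautner}, $T_\zeta$ acts trivially on $Z$. So do its conjugates, and hence the whole of $\Gamma_g$. By Theorem \ref{ergodic}, $Z=\C$.
\end{proof}

For a non-separating curve $\gamma$, let $Z_\gamma$ be the space of vectors fixed by all the twists $T_c$, where $c$ bounds a regular neighborhood of $\gamma\cup\delta$ and $\delta$ runs over the curves meeting $\gamma$ once. This is the part of $L^2(X)$ that Theorem \ref{local} does not reach.

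\begin{lem}\label{small}
The twist $T_\gamma$ fixes $Z_\gamma$ pointwise. If $\gamma$ and $\delta$ meet once, then $Z_\gamma\cap Z_\delta=\C$.
\end{lem}

\begin{proof}
Let $\zeta$ be a curve in $\Sigma\setminus\gamma$ which does not separate $\Sigma\setminus\gamma$. Since $T_\zeta$ fixes $\gamma$, it preserves $Z_\gamma$. Choose a curve $\delta'$ meeting each of $\gamma$ and $\zeta$ once, and let $c$ bound a regular neighborhood of $\gamma\cup\delta'$. If $\zeta$ could be made disjoint from $c$, it would lie in this one-holed torus, because it meets $\delta'$. Being disjoint from $\gamma$, it would then be isotopic to $\gamma$, which is false. So $T_c(\zeta)\ne\zeta$, and by Lemma \ref{mautner} the twist $T_\zeta$ fixes $Z_\gamma$ pointwise.

The surface obtained by cutting along $\gamma$ is a regular neighborhood of a chain of $2g-1\ge3$ such curves $\zeta$. The chain relation writes $T_\gamma^2$ as a product of their twists. Hence $T_\gamma^2$ fixes $Z_\gamma$ pointwise, and so does $T_\gamma$ by Section \ref{flows}.

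Finally, choose Humphries curves with $c_1=\gamma$ and $c_2=\delta$. The curves $c_0,c_3,\dots,c_{2g}$ lie in $\Sigma\setminus\gamma$. They do not separate it, since each meets another one of them once. A vector of $Z_\gamma\cap Z_\delta$ is therefore fixed by all the Humphries twists, and it is constant by Theorem \ref{ergodic}.
\end{proof}

\subsection{Squares of traces}

Let $\boM$ be the $\sigma$-algebra generated by the null sets and by the functions $t_\gamma^2$ for non-separating $\gamma$.

\begin{lem}\label{squares}
We have $L^2(X,\boM)=\boH_0$.
\end{lem}

\begin{proof}
The functions $t_\gamma^2$ are invariant under sign changes, which gives one inclusion. For the other one, we show that the function of a multicurve of class $0$ is $\boM$-measurable.

Consider the multiplicative group of real measurable functions which are non-zero almost everywhere, and take its quotient by the $\boM$-measurable ones. The group $\Gamma_g$ acts on this quotient. For non-separating $\gamma$, let $s(\gamma)$ be the class of $t_\gamma$, so that $s(\gamma)^2=1$. Expanding $(\tr a\tr b-\tr ab)^2=(\tr ab^{-1})^2$ shows that
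\begin{equation}\label{once}
s(T_\gamma^{\pm1}\delta)=s(\gamma)s(\delta)\qquad\text{if $\gamma$ and $\delta$ meet once.}
\end{equation}

Next, consider an embedded two-holed torus, cut into two pairs of pants by two curves. Let $b$ be the holonomy of a simple loop, based in one pair of pants, which crosses each of the two curves once. Let $a$ and $d$ be the holonomies of the two curves. We orient them in parallel, and join them to the base point along the first and the last part of the loop. The boundary holonomies are conjugate to $ad^{-1}$ and $b^{-1}abd^{-1}$, up to inversion. The elements $ab$, $bd$ and $abd$ correspond to the non-separating curves obtained by twisting the loop. The identity $\tr x\tr y=\tr xy+\tr xy^{-1}$, applied to the pairs $(ba,bd)$, $(abd,b)$ and $(b^{-1}ab,d)$, gives
\begin{equation}\label{twoholes}
\tr ad^{-1}+\tr b^{-1}abd^{-1}=\tr a\tr d+\tr ab\tr bd-\tr b\tr abd.
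\end{equation}

Apply this to a regular neighborhood of the Humphries curves $c_1,c_2,c_3$, with boundary curves $c_0$ and $c_0'$. Put $p=t_{c_1}t_{c_3}t_{c_0}$ and $p'=t_{c_1}t_{c_3}t_{c'_0}$. By \eqref{once}, each term on the right of \eqref{twoholes} has class $s(c_1)s(c_3)$. So $p+p'$ is $\boM$-measurable, and so are $p^2$ and $p'^2$. By Theorem \ref{basis}, $p+p'$ is non-zero almost everywhere. The formula $2p(p+p')=(p+p')^2+p^2-p'^2$ shows that $p$ is $\boM$-measurable. This means that $s(c_0)=s(c_1)s(c_3)$.

The subgroup generated by $s(c_1),\dots,s(c_{2g})$ therefore contains $s(c_0)$. By \eqref{once} it is invariant under the Humphries twists, so it contains every $s(\gamma)$. Any monomial in traces of non-separating curves is thus an $\boM$-measurable function times a product of distinct $t_{c_l}$ with $1\le l\le 2g$. If the monomial is invariant under sign changes, this product is empty, because $c_1,\dots,c_{2g}$ give a basis of $H_1(\Sigma,\Z_2)$.

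It remains to treat separating curves. A curve bounding a subsurface of genus $l\ge1$ cobounds a two-holed torus with a circle bounding a subsurface of genus $l-1$. By \eqref{twoholes} and induction on $l$, its trace is a polynomial in traces of non-separating curves. The same is then true of every multicurve. If the multicurve has class $0$, we average this polynomial over the sign changes. Only invariant monomials remain, and these are $\boM$-measurable.
\end{proof}

\subsection{Proof of the main theorem}

Let $\gamma$ be a non-separating curve, with angle $\alpha$ and dual sign change $\sigma$. Let $E_\gamma$ be the projection onto $Z_\gamma$. It is the infimum of the projections $\Pi''_0$ attached to all choices of $\delta$. Hence it lies in $\boA$ and commutes with $\alpha$.

Let $B\in\boA'$. By Theorem \ref{local}, the commutators $[B,m(\alpha)]$ and $[B,\sigma]$ vanish on the range of each $1-\Pi_0''$. So they vanish on the closed span of these ranges, which is the range of $1-E_\gamma$. It follows that $m(\alpha)(1-E_\gamma)$ and $\sigma(1-E_\gamma)$ lie in $\boA$.

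By Lemma \ref{small} we have $E_\gamma\le\Pi_0$, so $\sigma E_\gamma=E_\gamma$ and $\sigma\in\boA$. These sign changes generate $H^1(\Sigma,\Z_2)$. Therefore $B$ preserves each $\boH_h$.

Let $P$ be the projection onto the functions of mean zero. Choose $\delta$ meeting $\gamma$ once, and apply Lemma \ref{fill} with $Q=1$, $E=E_\gamma$ and $E'=E_\delta$. By Lemma \ref{small}, $E_0=1-P$. We obtain
$$P\,m(\alpha)\,P\in\boA\qquad\text{for all bounded Borel }m.$$

We now remove the projection $P$. Let $M_\gamma$ be multiplication by $t_\gamma^2=4\cos^2\alpha$, and let $v_\gamma=P(t_\gamma^2)$. These vectors are linearly independent by Theorem \ref{basis}. Write $v\otimes v'$ for the operator $f\mapsto\langle f,v'\rangle v$. Since $PM_\gamma(1-P)M_{\gamma'}P=v_\gamma\otimes v_{\gamma'}$, the algebra $\boA$ contains
\begin{align*}
PM_\gamma^2P-(PM_\gamma P)^2&=v_\gamma\otimes v_\gamma,\\
[PM_\gamma P,PM_{\gamma'}P]&=v_{\gamma'}\otimes v_\gamma-v_\gamma\otimes v_{\gamma'}.
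\end{align*}
Commutation with the first operator gives $Bv_\gamma=\tau_\gamma v_\gamma$ and $B^*v_\gamma=\ba{\tau_\gamma}v_\gamma$ for some scalar $\tau_\gamma$. Commutation with the second one gives
$$(\tau_{\gamma'}-\tau_\gamma)(v_{\gamma'}\otimes v_\gamma+v_\gamma\otimes v_{\gamma'})=0.$$
So $\tau_\gamma=\tau$ does not depend on $\gamma$. The operator $B_1=BP+\tau(1-P)$ lies in $\boA'$, and it commutes with each term of
$$M_\gamma=PM_\gamma P+v_\gamma\otimes1+1\otimes v_\gamma+\langle t_\gamma^2,1\rangle(1-P).$$
Hence $B_1$ commutes with $L^\infty(X,\boM)$.

By Lemma \ref{squares}, this algebra is maximal abelian on $\boH_0$. It is also maximal abelian on $\boH_h$, since multiplication by the sign of the function of a multicurve of class $h$ is a unitary map from $\boH_0$ onto $\boH_h$ which commutes with it. So $B_1$ acts on $\boH_h$ as multiplication by some $b_h\in L^\infty(X,\boM)$.

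As $n$ is even, each $T_\gamma^n$ preserves $\boH_h$. It commutes with $B_1$, so it fixes $b_h$. By Section \ref{flows}, $b_h$ is then fixed by every twist along a non-separating curve. By Theorem \ref{ergodic}, $b_h$ is constant.

We have shown that every operator commuting with $\Gamma_g(n)$ preserves each of the spaces $\C$, $\boH_+$ and $\boH_h$ for $h\ne0$, and acts on it as a scalar. This is the second statement of the theorem. The group $\Gamma_g$ permutes the non-zero classes $h$ transitively, so an operator commuting with $\Gamma_g$ has the same scalar on all the corresponding spaces $\boH_h$. The commutant of $\Gamma_g$ is therefore spanned by the projections onto $\C$, $\boH_+$ and $\boH_-$. This is the first statement, and the proof is complete.

\begin{thebibliography}{CoM}

\bibitem[BM]{BM} U. Bader and R. Muchnik, Boundary unitary representations---irreducibility and rigidity, {\it J. Mod. Dyn.} 5 (2011).

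\bibitem[BS]{BS} M. Sh. Birman and M. Solomyak, Double operator integrals in a Hilbert space, {\it Integral Equations Operator Theory} 47 (2003).

\bibitem[Bu]{Bu} D. Bullock, Rings of $SL_2(\C)$-characters and the Kauffman bracket skein module, {\it Comment. Math. Helv.} 72 (1997).

\bibitem[CM]{CM} L. Charles and J. March\'e, Multicurves and regular functions on the representation variety of a surface in $SU(2)$, {\it Comment. Math. Helv.} 87 (2012).

\bibitem[CMS]{CMS} D. Chasteen-Boyd, S. Maloni and S. Schlich, Dynamics and geometry of character varieties for surface groups, arXiv:2607.06473.

\bibitem[CoM]{CoM} F. Costantino and B. Martelli, An analytic family of representations for the mapping class group of punctured surfaces, {\it Geom. Topol.} 18 (2014).

\bibitem[FaM]{FaM} B. Farb and D. Margalit, {\it A primer on mapping class groups}, Princeton University Press, 2012.

\bibitem[FuM]{FuM} L. Funar and J. March\'e, The first Johnson subgroups act ergodically on $SU_2$-character varieties, {\it J. Differential Geom.} 95 (2013).

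\bibitem[Go86]{Go86} W. M. Goldman, Invariant functions on Lie groups and Hamiltonian flows of surface group representations, {\it Invent. Math.} 85 (1986).

\bibitem[Go97]{Go97} W. M. Goldman, Ergodic theory on moduli spaces, {\it Ann. of Math.} 146 (1997).

\bibitem[Go06]{Go06} W. M. Goldman, Mapping class group dynamics on surface group representations, in {\it Problems on mapping class groups and related topics}, Proc. Sympos. Pure Math. 74, Amer. Math. Soc., 2006.

\bibitem[GX]{GX} W. M. Goldman and E. Z. Xia, Ergodicity of mapping class group actions on $SU(2)$-character varieties, in {\it Geometry, rigidity, and group actions}, University of Chicago Press, 2011.

\bibitem[JW]{JW} L. C. Jeffrey and J. Weitsman, Toric structures on the moduli space of flat connections on a Riemann surface: volumes and the moment map, {\it Adv. Math.} 106 (1994).

\bibitem[LW]{LW} M. Larsen and Z. Wang, Density of the $SO(3)$ TQFT representation of mapping class groups, {\it Comm. Math. Phys.} 260 (2005).

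\bibitem[MN]{MN} J. March\'e and M. Narimannejad, Some asymptotics of topological quantum field theory via skein theory, {\it Duke Math. J.} 141 (2008).

\bibitem[MW]{MW} J. March\'e and M. Wolff, Transitivity of normal subgroups of the mapping class groups on character varieties, {\it Groups Geom. Dyn.}

\bibitem[NS]{NS} M. S. Narasimhan and C. S. Seshadri, Stable and unitary vector bundles on a compact Riemann surface, {\it Ann. of Math.} 82 (1965).

\bibitem[PS]{PS} J. H. Przytycki and A. S. Sikora, On skein algebras and $Sl_2(\C)$-character varieties, {\it Topology} 39 (2000).

\end{thebibliography}
\end{document}
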